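\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[top=1 in, bottom=1 in, left=1.2 in, right=1.2 in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\p{\partial} \def\ol{\overline} \def\O{\Omega} \def\e{\varepsilon}
\def\R{\mathbb{R}} \def\Hn{\mathbb{R}^n_+}
\def\cE{\mathcal{E}} \def\cQ{\mathcal{Q}} \def\cR{\mathcal{R}}
\def\be{\begin{equation}} \def\ee{\end{equation}}

\title{Rate, profile and location of generic blow-up\\ under local nonlinear Neumann conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the heat equation in a smooth bounded domain $\Omega\subset\R^n$, with flux $u^q$ through a part $\Gamma_1$ of the boundary and no flux through the rest. The case $\Gamma_1=\p\Omega$ is included. For every $n\ge2$ and every $q>1$, we prove that an open and dense set of nonnegative initial data leads to blow-up at the self-similar rate $(T^*-t)^{-1/(2(q-1))}$, with a universal one-dimensional profile, and away from the edge of $\Gamma_1$. This set contains almost every multiple of any datum, and all data whose solutions increase in time. It contains any given datum once $|\Gamma_1|$ is small enough. Moreover, for a residual set of data, and for almost all data, there is exactly one blow-up point. No symmetry, convexity or subcriticality is assumed.
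\end{abstract}

\section{Introduction}
\subsection{Problem and notations}
Let $\O\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary and outer normal $\nu$. Let $\Gamma_1\ne\emptyset$ be relatively open in $\p\O$. We assume that its edge $\widetilde\Gamma=\ol\Gamma_1\setminus\Gamma_1$ is empty, or is a smooth hypersurface of $\p\O$ with $\Gamma_1$ on one side. For $q>1$, consider
\be\label{prob}
\left\{\begin{array}{lll}
u_t=\Delta u &\text{in}&\O\times(0,T^*),\\
\p_\nu u=\mathbf 1_{\Gamma_1}u^q &\text{on}&\p\O\times(0,T^*),\\
u(\cdot,0)=u_0&\text{in}&\O.
\end{array}\right.\ee
The datum belongs to $X=\{u_0\in C(\ol\O):u_0\ge0,\ u_0\not\equiv0\}$, which carries the maximum norm. Let $N$ be the Neumann heat kernel of $\O$ and $S(t)$ its semigroup. By the solution we mean the maximal continuous solution of
\be\label{rep}
u(x,t)=S(t)u_0(x)+\int_0^t\!\!\int_{\Gamma_1}N(x,y,t-t')\,u^q(y,t')\,dS(y)\,dt'.\ee
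It is also the weak solution of \eqref{prob}. For $C^1$ data it is the classical solution of \cite{YZ16}, see \cite{YZ19}. It is positive for $t>0$ and blows up at a finite time $T^*=T^*(u_0)$ \cite{YZ16}. We put
\[\beta=\frac1{2(q-1)},\qquad M(t)=\max_{\ol\O\times[0,t]}u,\qquad M_0=M(0).\]
A point $a\in\ol\O$ is a \emph{blow-up point} if $u$ is unbounded in every neighborhood of $(a,T^*)$. Blow-up is of \emph{type I} if $M(t)\le C(T^*-t)^{-\beta}$, and of type II otherwise. We write $W$ for the bounded positive solution of
\be\label{W}
W''-\frac r2W'-\beta W=0\quad(r>0),\qquad -W'(0)=W(0)^q,\ee
found in \cite{FQ91} and given explicitly in \eqref{pq}. Constants $c,C>0$ may depend on $\O,\Gamma_1,q,u_0$ unless we say otherwise.

Yang and Zhou proposed \eqref{prob} as a model of a damaged heat shield, and estimated $T^*$ in terms of $q$, $M_0$ and the area $|\Gamma_1|$ \cite{YZ16,YZ18,YZ19}. These results tell when the solution blows up. The present paper asks how fast it does so, with what shape, and where. In particular, can blow-up occur on the edge, where the flux jumps?

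For $\Gamma_1=\p\O$ these questions have a long history, in which the Sobolev exponent $q_S=n/(n-2)_+$ is the main barrier. The type I estimate was proved for certain radial solutions by Fila and Quittner \cite{FQ91}, and for time-increasing solutions with $q<q_S$ by Hu and Yin \cite{HY94} and Hu \cite{Hu94a}. Quittner \cite{Qui20} obtained it for all positive solutions with $q<q_S$. In the half-space, with $q<q_S$, Chleb\'ik and Fila \cite{CF00} identified the profile as $W$. Single-point blow-up and finer expansions were obtained for symmetric data \cite{Hu94b,Har13a}. For large $n$ and $q$, Harada \cite{Har13b} constructed type II solutions in the half-space. We know of no result on the rate for $q>q_S$ without symmetry, even for time-increasing solutions. Nor do we know of a result on blow-up at the edge.

\subsection{Main results}
Our hypothesis is a lower bound for the blow-up time of slightly larger data.

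\begin{definition}
A datum $u_0\in X$ is \emph{regular} if there is $K>0$ such that
\be\label{reg}
T^*\big((1+\e)u_0\big)\ge T^*(u_0)-K\e\qquad\text{for all }\e>0.\ee
The set of regular data is denoted by $\cR$.
\end{definition}
Only small $\e$ matter in \eqref{reg}, since $K$ can be enlarged.

\begin{theorem}\label{T1}
Let $n\ge2$, $q>1$ and $u_0\in\cR$. Then the following hold.
\begin{itemize}
\item[(1)] Blow-up is of type I.
\item[(2)] The blow-up points form a compact subset of $\Gamma_1$. In particular, none lies on $\widetilde\Gamma$.
\item[(3)] For every blow-up point $a$ and every $L>0$,
\[\lim_{t\to T^*}\ \sup_{x\in\ol\O,\ |x-a|\le L\sqrt{T^*-t}}\ \bigg|(T^*-t)^\beta u(x,t)-W\Big(\frac{\operatorname{dist}(x,\p\O)}{\sqrt{T^*-t}}\Big)\bigg|=0.\]
\end{itemize}
\end{theorem}

The second result shows that the hypothesis is nearly always satisfied.

\begin{theorem}\label{T2}
Let $n\ge2$, $q>1$ and $u_0\in X$.
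\begin{itemize}
\item[(1)] $\cR$ is open in $X$, and $T^*$ is continuous at each point of $\cR$.
\item[(2)] $\lambda u_0\in\cR$ for almost every $\lambda>0$. In particular, $\cR$ is dense in $X$.
\item[(3)] If $u_t(\cdot,t)\ge0$ for some $t\in(0,T^*)$, then $u_0\in\cR$. This covers all constant data.
\item[(4)] There is $\gamma_0=\gamma_0(\O,q,u_0)>0$ such that $u_0\in\cR$ whenever $|\Gamma_1|\le\gamma_0$.
\end{itemize}
\end{theorem}

Let us compare these statements with what is known.
\begin{itemize}
\item By part (3), time-increasing solutions blow up at the type I rate for \emph{every} $q>1$. This removes the restriction on $q$ from \cite{HY94,Hu94a}. For $u_t=\Delta u+u^p$ the corresponding theorem is due to Friedman and McLeod \cite{FM85}. Applied to \eqref{prob}, their argument gives the exponent $2\beta$ instead of $\beta$.
\item By parts (1) and (2), the data with type II blow-up lie in a closed nowhere dense set which meets each ray in a null set. Matano and Merle \cite{MM11} proved that type I is generic among radial solutions of $u_t=\Delta u+u^p$.
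\item By part (4), Theorem \ref{T1} applies without any genericity assumption in the regime $|\Gamma_1|\to0$ studied in \cite{YZ16,YZ18,YZ19}.
\end{itemize}

The third result counts the blow-up points. For $u_t=u_{xx}+u^p$ on the line, generic single-point blow-up was proved by Herrero and Vel\'azquez \cite{HV92}.

\begin{theorem}\label{T3}
Let $n\ge2$ and $q>1$. The data in $\cR$ whose solutions have exactly one blow-up point contain a dense $G_\delta$ subset of $X$.

They also have full measure in the following sense. Let $g_0\in X$ be strictly positive. Let $g_1,g_2,\ldots\in X$ have dense linear span in $C(\ol\O)$ and satisfy $\sum\|g_i\|_\infty<\infty$. Then $u_0=\lambda(g_0+\sum_{i\ge1}\xi_ig_i)$ is such a datum for almost every $(\lambda,\xi)\in(0,\infty)\times(0,1)^{\mathbb N}$, with respect to the product of Lebesgue measures.
\end{theorem}

We make no claim about the exceptional data. In view of \cite{Har13b}, one does not expect Theorem \ref{T1} to hold for all data.

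\subsection{Outline of the approach}
Let $v$ be the derivative of the solution with respect to the size of the datum. It is a positive solution of the linearized problem. Condition \eqref{reg} prevents $v$ from exceeding $(T^*-t)^{-\beta-1}$ throughout a parabolic neighborhood of a point of $\ol\Gamma_1$. We prove a matching lower bound at the places where $u$ concentrates.

An almost monotone energy of Giga--Kohn type \cite{GK85,CF00} shows that $u$ is nearly self-similar at most scales. For $q\ge q_S$ the self-similar limits may be singular, and they are not classified. The key fact is Lemma \ref{rigid}: along every nonzero limit other than $W$, the function $v$ grows faster than $(T^*-t)^{-\beta-1}$. The lemma allows an arbitrary radiating set, so the same argument excludes blow-up on the edge. For Theorem \ref{T3}, we show that two different blow-up points would prevent $T^*$ from being differentiable.

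Several ideas come from elsewhere. The use of stability and of monotone families to discard singularities comes from mean curvature flow \cite{CM12,CCMS24}; see \cite{WWW24} for the stability of self-similar solutions of $u_t=\Delta u+u^p$. The test function in Lemma \ref{rigid} is modelled on the one used by D\'avila, Dupaigne and Wei \cite{DDW17} for homogeneous solutions of the fractional Lane--Emden equation. The concave change of unknown in Lemma \ref{comp} is from \cite{BCMR96}.

\subsection{Organization}
Section \ref{S2} contains the comparison results, the rigidity lemma and the energy estimates. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}.

\section{Auxiliary lemmas}\label{S2}
From now on $u$ is the solution with datum $u_0$, and $T=T^*(u_0)$. The solution with datum $(1+\e)u_0$ is called $u_\e$.

\subsection{Comparison and the linearized problem}
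We use the following standard facts. On bounded time intervals (see \cite{GS11,Ouh05}),
\be\label{gauss}
N(x,y,t)\ge ct^{-n/2}e^{-C|x-y|^2/t},\qquad N+t|\p_tN|\le Ct^{-n/2}e^{-c|x-y|^2/t}.\ee
In particular $\int_{\p\O}N\,dS(y)\le Ct^{-1/2}$. Bounded solutions of the heat equation with bounded flux satisfy local H\"older estimates up to the boundary. Linear problems with a bounded Robin coefficient are well posed in $L^2$, and map $L^2$ continuously into $C(\ol\O)$ in positive time \cite{LSU68,Ouh05}.

The comparison principle holds for bounded weak sub- and supersolutions, and solutions of \eqref{prob} depend Lipschitz continuously on the data on compact time intervals. Hence $T^*$ is nonincreasing and lower semicontinuous. A convex combination of solutions is a supersolution, so
\be\label{qc}
T^*\big(\theta f_1+(1-\theta)f_2\big)\ge\min\{T^*(f_1),T^*(f_2)\},\qquad 0\le\theta\le1.\ee
Let $U(t,t')$ be the solution operator of the linearized problem
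\be\label{lin}
z_t=\Delta z\ \text{ in }\O,\qquad \p_\nu z=q\mathbf 1_{\Gamma_1}u^{q-1}z\ \text{ on }\p\O,\ee
and put $v(t)=U(t,0)u_0$. Then $v(t)\ge S(t-t')v(t')$ for $t>t'$. In particular $v\ge c>0$ on $\ol\O\times[T/2,T)$.

\begin{lemma}\label{timereg}
If $T'<T$, then $|u_t|\le C/t$ on $\ol\O\times(0,T']$, with $C=C(\O,q,T',M(T'))$. For $t>0$, $u_t$ is a continuous weak solution of \eqref{lin}, and $u_t(t)\in C(\ol\O)$ depends continuously on $u_0$. Moreover $u\in L^\infty_{loc}((0,T);W^{1,r}\cap W^{2,p})$ for all $r<\infty$ and $1<p<2$.
\end{lemma}
\begin{proof}
For $\theta\in(\frac12,1)$, write \eqref{rep} at time $\theta t$ and replace $t'$ by $\theta t'$. By \eqref{gauss}, $d(t)=\|u(\theta t)-u(t)\|_\infty$ satisfies
\[d(t)\le C(1-\theta)+C\int_0^t(t-t')^{-1/2}d(t')\,dt'.\]
Hence $d\le C(1-\theta)$, which is the first claim. The difference quotients in $t$ are therefore locally bounded, and they solve linear Robin problems with bounded coefficients. The H\"older and energy estimates give the second claim. Finally, $\Delta u(t)$ and $\p_\nu u(t)$ are bounded, so $u(t)\in W^{1,r}$ for all $r$. Since $\mathbf 1_{\Gamma_1}\in W^{1-1/p,p}(\p\O)$ for $p<2$, the flux lies in this space too, and $u(t)\in W^{2,p}$.
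\end{proof}

\begin{lemma}\label{comp}
The following hold, as long as the solutions involved exist.
\begin{itemize}
\item[(1)] The solution $\tilde u$ with datum $\tilde u_0$ satisfies $\tilde u\ge u+U(t,0)(\tilde u_0-u_0)$.
\item[(2)] $|u_t|\le Cv$ for $t\ge T/2$.
\item[(3)] $u_\e\ge(1+\e)u$, and $T^*((1+\e)u_0)\le T-c\e$ for small $\e>0$.
\item[(4)] If $u_0\in\cR$, then $M(t)\le C(T-t)^{-2\beta}$ and $\int_\O|\nabla u|^2\le C(T-t)^{-2\beta(q+1)}$ for $t\ge T/2$.
\end{itemize}
\end{lemma}
\begin{proof}
By convexity, $\tilde u-u$ is a supersolution of \eqref{lin}. This gives (1). Part (2) holds at $t=T/2$, and so at later times by comparison. The function $(1+\e)u$ is a subsolution of \eqref{prob}, and $(1+\e)u(T/2)\ge u(T/2+c\e)$ by Lemma \ref{timereg}. This gives (3).

For (4), let $0<\e\le1$ and put
\[F(z)=z(1+\delta z^{q-1})^{-2\beta},\qquad \delta=\big(1-(1+\e)^{1-q}\big)M_0^{1-q}.\]
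The function $F$ is concave, $F'(z)z^q=F(z)^q$, and $F((1+\e)u_0)\ge u_0$. So $F(u_\e)$ is a supersolution, and $u\le F(u_\e)\le\delta^{-2\beta}\le C\e^{-2\beta}$ as long as $u_\e$ exists. We may assume $K\ge T$ in \eqref{reg}, and we take $\e=(T-t)/(2K)$. The gradient bound follows because $\frac12\int_\O|\nabla u|^2-\frac1{q+1}\int_{\Gamma_1}u^{q+1}$ is nonincreasing.
\end{proof}

\subsection{One identity and the rigidity of stable profiles}
For $\alpha>0$ and $r\ge0$, set
\[f_\alpha(r)=\int_0^\infty e^{-\xi^2-r\xi}\xi^{2\alpha-1}\,d\xi,\qquad h_\alpha=\frac{f_\alpha}{f_\alpha(0)},\qquad p_\alpha=-h_\alpha'(0)=\frac{f_{\alpha+1/2}(0)}{f_\alpha(0)}.\]
Integration by parts gives $h_\alpha''-\frac r2h_\alpha'=\alpha h_\alpha$ and $f_{\alpha+1}(0)=\alpha f_\alpha(0)$. Since $\beta+\frac12=q\beta$, we obtain
\be\label{pq}
p_{\beta+1}=q\,p_\beta,\qquad W=p_\beta^{2\beta}h_\beta.\ee
Note that $h_\alpha(r)$ is the mean of $e^{-r\xi}$ for the probability density proportional to $e^{-\xi^2}\xi^{2\alpha-1}$. The functions $e^{-r\xi}$ and $\xi^k$, $k=1,2$, are oppositely monotone. So Chebyshev's integral inequality gives
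\be\label{hh}
|h_\alpha'|\le p_\alpha h_\alpha,\qquad h_{\beta+1}\le h_\beta.\ee

Let $\Hn=\{y_n>0\}$ and $\rho=e^{-|y|^2/4}$. We regard $h_\alpha$ and $W$ as functions of $y_n$. On the weighted space $H^1_\rho=H^1(\Hn,\rho\,dy)$, define
\[\cQ_\alpha(\phi,\psi)=\int_{\Hn}(\nabla\phi\cdot\nabla\psi+\alpha\phi\psi)\rho,\qquad \cQ_\alpha(\phi)=\cQ_\alpha(\phi,\phi).\]
Multiplying $\operatorname{div}(\rho\nabla h_\alpha)=\alpha\rho h_\alpha$ by $\phi^2/h_\alpha$ and integrating, we get
\be\label{id}
\cQ_\alpha(\phi)=p_\alpha\int_{\p\Hn}\phi^2\rho+\int_{\Hn}h_\alpha^2\,\big|\nabla(\phi/h_\alpha)\big|^2\r\ee
for $\phi\in C_c^\infty(\ol{\Hn})$. By density and \eqref{hh}, this holds for all $\phi\in H^1_\rho$.

\begin{lemma}\label{rigid}
Let $G\subset\p\Hn$ be measurable. Let $w\in H^1_\rho$ satisfy $w\ge0$, $w\not\equiv0$ and $\mathbf 1_Gw^q\in L^1_{loc}(\p\Hn)$. Suppose that for all $\phi\in C_c^\infty(\ol{\Hn})$,
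\be\label{stab}
\cQ_\beta(w,\phi)=\int_Gw^q\phi\rho,\qquad q\int_Gw^{q-1}\phi^2\rho\le\cQ_{\beta+1}(\phi).\ee
Then $G$ has full measure in $\p\Hn$, and $w=W$.
\end{lemma}
\begin{proof}
The equation in \eqref{stab} extends to bounded $\phi\in H^1_\rho$ with compact support. Approximating $w$ from below by such functions gives $\cQ_\beta(w)\le\int_Gw^{q+1}\rho$. The inequality in \eqref{stab} extends to all of $H^1_\rho$ by Fatou's lemma. We apply it to
\[\phi=w\,h_{\beta+1}/h_\beta.\]
This function belongs to $H^1_\rho$ by \eqref{hh}, and it has the same trace as $w$. Hence $q\cQ_\beta(w)\le\cQ_{\beta+1}(\phi)$. Expand both sides by \eqref{id}. The boundary terms cancel by \eqref{pq}, and there remains
\[\int_{\Hn}\big(q\,h_\beta^2-h_{\beta+1}^2\big)\big|\nabla(w/h_\beta)\big|^2\rho\le0.\]
The weight is positive by \eqref{hh}. So $w=\kappa h_\beta$ with a constant $\kappa>0$. The equation now reads $\kappa p_\beta=\kappa^q\mathbf 1_G$ almost everywhere, and the lemma follows.
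\end{proof}

\subsection{Similarity variables and the energy}
In this subsection $u_0\in\cR$. A \emph{center} is a point $(x_0,t_0)\in\ol\Gamma_1\times[3T/4,T]$. All constants will be independent of the center.

For each $x_0\in\ol\Gamma_1$ we choose a chart $\Psi$ from a closed half-ball $\ol{B^+_{r_0}}\subset\ol{\Hn}$ onto a neighborhood of $x_0$ in $\ol\O$. We require that $\Psi(0)=x_0$, that $D\Psi(0)$ be orthogonal, and that $\p\O$ and $\Gamma_1$ correspond to
\[\{z_n=0\}\qquad\text{and}\qquad\{z_n=0,\ z_1>-b\},\qquad b=b(x_0)\in[0,\infty].\]
Thus $b=0$ exactly when $x_0\in\widetilde\Gamma$. To get $\Psi$, straighten $\p\O$ and $\widetilde\Gamma$, translate, and apply the Gram--Schmidt process in the order $e_2,\dots,e_{n-1},e_1,e_n$. Finitely many families of such charts, each depending smoothly on $x_0$, suffice. So $r_0$ and the bounds on $\Psi$ are uniform.

With $\tau=e^{-s}=t_0-t$, define
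\[w(y,s)=\tau^\beta u\big(\Psi(\sqrt\tau y),t\big),\qquad \omega(y,s)=\tau^{\beta+1}v\big(\Psi(\sqrt\tau y),t\big).\]
Let $G(s)=\{y_n=0,\ y_1>-be^{s/2}\}$. This set does not shrink as $s$ increases. Let $J$ and $H$ be the volume and surface Jacobians of $\Psi$, and let $A=J\,(D\Psi^{\mathsf T}D\Psi)^{-1}$, all evaluated at $\sqrt\tau y$. Put $\mathbf b=\frac12(Jy-Ay)$. For compactly supported $\phi$, the weak form of \eqref{prob} becomes
\be\label{weq}
\int_{\Hn}\big(Jw_s\phi+A\nabla w\cdot\nabla\phi+\beta Jw\phi+\phi\,\mathbf b\cdot\nabla w\big)\rho=\int_{G(s)}Hw^q\phi\rho.\ee
The function $\omega$ satisfies the same identity, with $\beta+1$ in place of $\beta$ and $qw^{q-1}\omega$ in place of $w^q$. For $|y|\le2s$ and large $s$,
\be\label{coef}
|J-1|+|H-1|+|A-\mathrm{Id}|+|\mathbf b|+|J_s|+|H_s|+|A_s|\le Ce^{-s/4}.\ee
Let $\chi=\chi_0(y/s)$, where $\chi_0\in C_c^\infty(B_2)$, $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$. Set
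\begin{gather*}
I=\int Jw^2\chi^2\rho,\qquad Y=\int Jw_s^2\chi^2\rho,\qquad P=\int(A\nabla w\cdot\nabla w+\beta Jw^2)\chi^2\rho,\\
R=\int_{G(s)}Hw^{q+1}\chi^2\rho,\qquad D=P+R,\qquad E=\frac P2-\frac R{q+1}.
\end{gather*}
For fixed $s$, and within one family of charts, $I$, $P$ and $R$ depend continuously on the center.

\begin{lemma}\label{energy}
There are an integer $s_1$ and a constant $C^*$ such that $\cE=E+C^*e^{-s/4}$ satisfies, for $s\ge s_1$,
\be\label{mono}
0\le\cE\le C,\qquad \cE'\le-\tfrac14Y,\qquad I(s)+\int_s^{s+1}D\le C\cE(s).\ee
Moreover,
\be\label{RP}
R-P=\int Jww_s\chi^2\rho+O\big(e^{-s/4}(D+1)\big).\ee
\end{lemma}
\begin{proof}
Since $T-t\ge\tau$, Lemma \ref{comp}(4) bounds $w$ and $\int_{B^+_{2s}}|\nabla w|^2$ by $Ce^{Cs}$. Derivatives of $\chi$ vanish unless $|y|\ge s$, where $\rho\le e^{-s^2/4}$. So any term containing a derivative of $\chi$, but not $w_s$, is $O(e^{-s})$. Taking $\phi=\chi^2w$ in \eqref{weq} and using \eqref{coef} gives \eqref{RP}. In the same way,
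\be\label{Ip}
\tfrac12I'=R-P+O\big(e^{-s/4}(D+1)\big).\ee

Next take $\phi=\chi^2w_s$. This is allowed by Lemma \ref{timereg}, since $\nabla w_s\in L^p_{loc}$ for $p<2$ and $\nabla w\in L^r_{loc}$ for all $r$. The growth of $G(s)$ contributes a nonnegative term to $R'$, hence a nonpositive term to $E'$. We treat the terms containing $w_s\,\mathbf b\cdot\nabla w$ and $w_s\nabla\chi\cdot A\nabla w$ by Young's inequality. The result is
\be\label{Ep}
E'\le-\tfrac12Y+Ce^{-s/4}(D+1).\ee

Let $k=(q+3)/2$. Since $2<k<q+1$,
\be\label{kE}
kE+R-P\ge cD.\ee
By \eqref{RP}, \eqref{kE} and $\beta I\le P$, we have $D\le C(E^++Y+1)$ for $s\ge s_1$, if $s_1$ is large. Enlarging $s_1$, we get from \eqref{Ep} that $E'\le-\frac14Y+Ce^{-s/4}(E^++1)$. Since $E(s_1)\le C$, Gronwall's lemma gives $E\le C$. Hence $\cE'\le-\frac14Y$ for large $C^*$.

By \eqref{Ip} and \eqref{kE}, with $s_1$ and $C^*$ large, $I'\ge cI+cD-2k\cE$. If $t_0<T$, then $I$ is bounded as $s\to\infty$. Multiply by $e^{-cs}$, integrate, and use that $\cE$ is nonincreasing:
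\[I(s)+c\int_s^\infty e^{-c(s'-s)}D(s')\,ds'\le\frac{2k}c\,\cE(s).\]
This proves \eqref{mono} for $t_0<T$. The case $t_0=T$ follows by continuity in $t_0$.
\end{proof}

The energy stays away from zero at centers where $u$ is large and nearly maximal.

\begin{lemma}\label{nontriv}
For each $\Lambda\ge1$ there are $c_0>0$ and $m_0$ with the following property. Let $(x_0,t_0)$ be a center with $t_0<T$ and $m=u(x_0,t_0)\ge m_0$. Put $r=m^{1-q}$ and assume that
\be\label{doub}
\begin{split}
&u\le2m\ \text{ on }\big(\Gamma_1\cap B_r(x_0)\big)\times[t_0-r^2,t_0],\\
&\|u(t_0-\tau)\|_\infty\le\Lambda\tau^{-\beta}\ \text{ for }0<\tau\le r^2.
\end{split}\ee
Then $\cE(s)\ge c_0$ for $s_1\le s\le-2\ln r$.
\end{lemma}
\begin{proof}
Apply \eqref{rep} at $(x_0,t_0)$, starting from time $t_0-\tau$ with $\tau=\delta r^2$. Split the boundary integral at $|y-x_0|=r$. Since $m=r^{-2\beta}$, \eqref{gauss} and \eqref{doub} bound it by
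\[C\sqrt\delta\,m+C\Lambda^qm\int_0^\delta h^{-\beta-1}e^{-c/h}\,dh.\]
This is at most $m/2$ for a small $\delta=\delta(\Lambda)<1$. Therefore
\[\int_\O N(x_0,y,\tau)u(y,t_0-\tau)\,dy\ge\tfrac12\delta^\beta\tau^{-\beta}.\]
The region $|y-x_0|>L\sqrt\tau$ contributes at most $C\Lambda e^{-cL^2}\tau^{-\beta}$. Fixing a large $L=L(\Lambda)$, we find $I(-\ln\tau)\ge c(\Lambda)$. Now use \eqref{mono}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}
Let $u_0\in\cR$. For a given center and $s\ge s_1$, put
\[\mu(s)=\inf_{B_1^+}\omega(\cdot,s).\]
Since $v\ge c$, we have $\mu(s)\ge ce^{-(\beta+1)s}$. From $v(t)\ge S(t-t')v(t')$ and \eqref{gauss}, we get for $1\le L\le s$ and $s'\ge s+1$
\be\label{harn}
\inf_{B_L^+}\omega(\cdot,s')\ge c_L\,e^{-(\beta+1)(s'-s)}\int_{B_L^+}\omega(y,s)\,dy.\ee
In particular, $\mu(s+1)\ge\vartheta\mu(s)$ for a constant $\vartheta\in(0,1)$.

\begin{lemma}\label{upper}
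For every center and $s\ge s_1$, we have $\mu(s)\le Ce^{-s}/(T-t_0+e^{-s})$.
\end{lemma}
\begin{proof}
Let $t=t_0-e^{-s}$, $r=\frac12e^{-s/2}$ and $\e=(T-t)/(2K)$. By \eqref{reg}, $u_\e$ exists on $[0,t+r^2]$. Let $m$ be the infimum of $u_\e(t)$ over $\O\cap B_r(x_0)$.

Using the chart, choose $\Sigma\subset\Gamma_1\cap B_{r/2}(x_0)$ to be the image of a box whose sides are comparable to $r$. Then $|\Sigma\cap B_\varrho(x)|\ge c\varrho^{n-1}$ for $x\in\Sigma$ and $\varrho\le r$. By \eqref{rep} and \eqref{gauss}, $\eta(h)=\inf_\Sigma u_\e(t+h)$ satisfies
\[\eta(h)\ge cm+c\int_0^h(h-h')^{-1/2}\eta^q(h')\,dh'\ge cm+\frac cr\int_0^h\eta^q(h')\,dh',\qquad 0\le h\le r^2.\]
Since $\eta$ stays finite, comparison with the corresponding ordinary differential equation gives $m\le Cr^{-2\beta}$. By Lemma \ref{comp}(1), $\e v\le u_\e$. Hence $\mu(s)\le e^{-(\beta+1)s}m/\e$, which proves the lemma.
\end{proof}

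In the next statement the subscript $k$ refers to the $k$th center.

\begin{proposition}\label{limit}
Consider a sequence of centers, and integers $j_k\to\infty$ and $L_k\to\infty$. Suppose that for some $c_0,C_0>0$,
\begin{gather}
\cE_k(j_k+L_k)\ge c_0,\qquad \cE_k(j_k)-\cE_k(j_k+L_k)\to0,\label{h1}\\
\mu_k(j)\le C_0\mu_k(j_k)\quad\text{for all integers }j\in[j_k,j_k+L_k].\label{h2}
\end{gather}
Then $w_k(y,j_k+s)\to W(y_n)$ in $L^2_{loc}(\ol{\Hn}\times[0,\infty))$. Moreover,
\[b_ke^{j_k/2}\to\infty\qquad\text{and}\qquad\liminf_{k\to\infty}\mu_k(j_k)>0.\]
\end{proposition}
\begin{proof}
It is enough to prove the conclusions along a subsequence of any given subsequence. We translate $s$ so that $j_k$ becomes $0$.

{\bf Step 1.} We first extract a limit. By \eqref{mono} and \eqref{h1}, $w_k$ is bounded in $H^1_{loc}$ of space-time, and $\int_0^{L_k}Y_k\,ds\to0$. So we may assume that $w_k$ converges to a function $w\in H^1_\rho$ which does not depend on $s$. The convergence is weak in $H^1_{loc}$ and strong in $L^p_{loc}$ for some $p>2$. The traces converge in $L^2_{loc}$ and almost everywhere. We may also assume that $b_ke^{j_k/2}\to\bar b\in[0,\infty]$.

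By \eqref{mono}, $\mathbf 1_{G_k(s)}w_k^q$ is bounded in $L_{loc}^{(q+1)/q}$, so it converges in $L^1_{loc}$. Thus we can pass to the limit in \eqref{weq}. For almost every $s>0$, $w$ solves the equation in \eqref{stab} with $G=\{y_n=0,\ y_1>-\bar be^{s/2}\}$. The left side of that equation does not depend on $s$. So neither does $\mathbf 1_Gw^q$, nor $\mathbf 1_Gw^{q-1}$. We fix one such $G$.

{\bf Step 2.} We derive a stability inequality. Let $\ell_k=\ln(\omega_k/\mu_k(0))$. By \eqref{harn} and \eqref{h2}, for fixed $L$ and $s\ge1$, and for large $k$,
\be\label{ell}
\ell_k(\cdot,s)\ge-C_L-(\beta+1)s\ \text{ on }B_L^+,\qquad \int_{B_L^+}e^{\ell_k(y,s)}\,dy\le C_L.\ee
Here $C_L$ does not depend on $s$, and the bounds are uniform for $s$ in bounded sets. In particular, $\ell_k$ is bounded in $L^r_{loc}(\ol{\Hn}\times[1,\infty))$ for every $r<\infty$.

Let $\phi$ be a bounded $H^1$ function of $(y,s)$, supported in a fixed compact subset of $\ol{\Hn}\times[1,\infty)$ and vanishing at $s=1$. Test the equation for $\omega_k$ with $\phi^2/\omega_k$. By \eqref{coef}, the terms containing $\nabla\ell_k$ satisfy
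\[2\phi A\nabla\ell_k\cdot\nabla\phi-\phi^2A\nabla\ell_k\cdot\nabla\ell_k+\phi^2\mathbf b\cdot\nabla\ell_k\le(1+o(1))|\nabla\phi|^2+o(1)\phi^2.\]
Therefore
\be\label{picone}
q\iint_{G_k(s)}Hw_k^{q-1}\phi^2\rho\le(1+o(1))\int\cQ_{\beta+1}(\phi)\,ds-\iint\ell_k\,\p_s(J\phi^2)\rho.\ee

Take $\phi=\theta(s)\psi(y)$ with $\psi\in C_c^\infty(\ol{\Hn})$. Here $\theta$ increases from $0$ to $1$ on $[1,2]$, equals $1$ on $[2,L']$, and decreases to $0$ on $[L',L'+1]$. Use the first bound in \eqref{ell} on $[1,2]$ and the second on $[L',L'+1]$. Since $J_s\to0$, the last term in \eqref{picone} is at most $C_\psi+o(1)$, with $C_\psi$ independent of $L'$. Let $k\to\infty$, using Fatou's lemma on the left. Then divide by $\int\theta^2ds$ and let $L'\to\infty$. This gives the inequality in \eqref{stab}.

{\bf Step 3.} We show that $w\not\equiv0$. Suppose $w\equiv0$, and take $\phi=\zeta w_k$ in \eqref{picone}, where $\zeta\in C_c^\infty(\ol{\Hn}\times(1,4))$. The last term is at most
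\[C\iint_{\operatorname{supp}\zeta}|\ell_k|\big(w_k^2+w_k|\p_sw_k|\big).\]
This tends to $0$ by H\"older's inequality, because $w_k\to0$ in $L^p_{loc}$ with $p>2$. Testing \eqref{weq} with $\zeta^2w_k$ gives
\[\int\cQ_{\beta+1}(\zeta w_k)\,ds=\iint_{G_k(s)}H\zeta^2w_k^{q+1}\rho+o(1).\]
Since $q>1$, \eqref{picone} forces the last integral to tend to $0$.

To control large $y$, apply \eqref{mono} at all centers $(x',t_k)$ with $x'\in\ol\Gamma_1$, where $t_k$ is the time of the $k$th center. It follows that $\int_2^3\int_{G_k(s)\cap B_1(y')}\chi^2w_k^{q+1}\le C$ uniformly in $y'$. So the contribution of $|y|>L$ to $\int_2^3R_k\,ds$ tends to $0$ as $L\to\infty$, uniformly in $k$. Hence $\int_2^3R_k\,ds\to0$.

Finally, $2E=\frac{q-1}{q+1}R-(R-P)$. By \eqref{RP}, the bound $I_k\le C$ and $\int Y_k\to0$, we have $\int_2^3(R_k-P_k)\,ds\to0$. Thus $\int_2^3\cE_k\,ds\to0$, which contradicts \eqref{h1}.

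{\bf Step 4.} Lemma \ref{rigid} now gives $w=W$ and $\bar b=\infty$. In similarity variables, Lemma \ref{comp}(2) reads
\[\big|\p_sw_k+\tfrac12y\cdot\nabla w_k+\beta w_k\big|\le C\omega_k.\]
The expression between the bars converges weakly to $\frac12y_nW'+\beta W=W''>0$. Hence $\int_1^2\int_{B_1^+}\omega_k\ge c$ for large $k$. By \eqref{harn} and \eqref{h2}, this integral is at most $C\mu_k(3)\le CC_0\mu_k(0)$.
\end{proof}

\begin{lemma}\label{lower}
For each $c_0>0$ there is $c_1>0$ such that, for every center and every integer $j\ge s_1$, $\cE(j)\ge c_0$ implies $\mu(j)\ge c_1$.
\end{lemma}
\begin{proof}
Choose $\theta_0>0$ with $\mu(s_1)\ge\theta_0$ for all centers. Given an integer $L\ge1$, put $\theta_i=\vartheta^{iL}\theta_0$. If the lemma fails, there are a center and an integer $j^*$ with $\cE(j^*)\ge c_0$ and $\mu(j^*)<\theta_{L+1}$.

For $1\le i\le L+1$, let $j^i$ be the last integer in $[s_1,j^*]$ at which $\mu\ge\theta_i$. Since $\mu(j+1)\ge\vartheta\mu(j)$, we have
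\[j^i+L\le j^{i+1}<j^*,\qquad \mu(j^i)<\theta_i/\vartheta\le\vartheta^{L-1}\theta_0\qquad(1\le i\le L).\]
By \eqref{mono}, $\cE$ drops by at most $C/L$ on one of the intervals $[j^i,j^i+L]$, $i\le L$. On that interval $\cE\ge c_0$, and $\mu\le\mu(j^i)$ at all integers.

Let $L\to\infty$. Then $\mu(j^i)\to0$, and this forces $j^i\to\infty$. So these intervals satisfy the hypotheses of Proposition \ref{limit} and violate its last conclusion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
{\bf Step 1.} We prove (1). Let $t$ be close to $T$. By the maximum principle, $M(t)=u(x_0,t_0)$ for a center with $t_0\le t$. Put $r=M(t)^{1-q}$ and $j=\lfloor-2\ln r\rfloor$. Condition \eqref{doub} holds with $\Lambda=1$. By Lemmas \ref{nontriv}, \ref{lower} and \ref{upper},
\[c_1\le\mu(j)\le\frac{Cr^2}{T-t_0}\le\frac{C\,M(t)^{-1/\beta}}{T-t}.\]
Thus $M(t)\le C(T-t)^{-\beta}$.

{\bf Step 2.} Let $a$ be a blow-up point. We show that $(a,T)$ is a center whose energy stays above some $c_0>0$. If $u$ were bounded on $(\Gamma_1\cap B_\varrho(a))\times(0,T)$ for some $\varrho>0$, then \eqref{rep}, \eqref{gauss} and Step 1 would bound $u$ near $a$. So $a\in\ol\Gamma_1$, and $u$ is unbounded on each of these sets.

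We pick points by the usual doubling argument \cite{PQS07}. Let
\[d(x,t)=\min\big\{\varrho-|x-a|,\ \sqrt{t-T+\varrho^2}\big\}.\]
Maximize $d^{2\beta}u$ over $(\ol\Gamma_1\cap\ol{B_\varrho(a)})\times[T-\varrho^2,t']$, and call the maximum point $(x_0,t_0)$. As $t'\to T$, we have $m=u(x_0,t_0)\to\infty$ and $d(x_0,t_0)/r\to\infty$, where $r=m^{1-q}$. On the cylinder in \eqref{doub} we have $d\ge d(x_0,t_0)-r$, so $u\le2m$ there. The second condition in \eqref{doub} holds by Step 1, with a fixed $\Lambda$.

Letting $\varrho\to0$, we obtain centers which converge to $(a,T)$, with $r\to0$, and to which Lemma \ref{nontriv} applies. By continuity in the center, the energy at $(a,T)$ satisfies $\cE(s)\ge c_0$ for all $s\ge s_1$.

{\bf Step 3.} At the center $(a,T)$, the function $\cE$ decreases to a positive limit. By Lemmas \ref{lower} and \ref{upper}, $c_1\le\mu(j)\le C$ for all integers $j\ge s_1$. So Proposition \ref{limit} applies to every sequence $j_k\to\infty$, with $L_k=k$.

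It gives $b(a)>0$, that is, $a\in\Gamma_1$. The set of blow-up points is closed, so (2) follows. By Step 1, $w$ is bounded, hence locally uniformly H\"older continuous. Therefore $w(\cdot,s)\to W$ locally uniformly in $\ol{\Hn}$ as $s\to\infty$. Since $\operatorname{dist}(\Psi(z),\p\O)=z_n(1+O(|z|))$, this is (3).
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}
Fix $t_1\in(0,T)$ and write $f=u(t_1)$, $f'=u_t(t_1)$ and $\theta=T-t_1$. Thus $f>0$ and $T^*(f)=\theta$. By Lemma \ref{timereg}, $u(t_1\pm h)=f\pm hf'+o(h)$ uniformly on $\ol\O$. If $u_0\in\cR$, then \eqref{reg} and Lemma \ref{comp}(3) give
\be\label{back}
T^*\Big(\big(1+\tfrac h{2K}\big)u(t_1-h)\Big)\ge\theta+\frac h2,\qquad 0<h<t_1.\ee

\begin{lemma}\label{crit}
$u_0\in\cR$ if and only if there are $\delta,h>0$ such that
\be\label{open}
(1+\delta)f-hf'>0\qquad\text{and}\qquad T^*\big((1+\delta)f-hf'\big)>\theta.\ee
\end{lemma}
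\begin{proof}
If $u_0\in\cR$, then \eqref{open} follows from \eqref{back}, with $h$ small and $\delta=h/(4K)$.

Conversely, assume \eqref{open}. By \eqref{qc}, $T^*(f+\sigma(\delta f-hf'))\ge\theta$ for $0<\sigma\le1$. For small $\sigma$ this datum lies above $(1+\sigma\delta/2)u(t_1-\sigma h)$. By Lemma \ref{comp}(3), the solution starting from the latter lies above $(1+\sigma\delta/2)f$ at time $\sigma h$. Hence
\[T^*\big((1+\sigma\delta/2)f\big)\ge\theta-\sigma h.\]
Since $u_\e(t_1)\le(1+C\e)f$ for small $\e$, this gives \eqref{reg}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
(1) Let $u_0\in\cR$. We know that $T^*$ is lower semicontinuous. Suppose that $u_0^k\to u_0$ and $T^*(u_0^k)\ge T+\eta$ with $\eta>0$. Let $u^k$ be the corresponding solutions. For small $h$, \eqref{qc} and \eqref{back} show that the datum
\[\tfrac12u^k(t_1+h)+\tfrac12\big(1+\tfrac h{2K}\big)u(t_1-h)\]
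has blow-up time at least $\theta$. For small $h$ and then large $k$, this datum exceeds $(1+\frac h{8K})f$. This contradicts Lemma \ref{comp}(3). So $T^*$ is continuous at $u_0$. Now $f$, $f'$ and $\theta$ are all continuous at $u_0$, and the lower semicontinuity of $T^*$ shows that \eqref{open} persists for nearby data.

(2) The function $\lambda\mapsto T^*(\lambda u_0)$ is monotone, so it has a finite derivative almost everywhere.

(3) We have $\int_\O u_t=\int_{\Gamma_1}u^q>0$. So $u_t(t)\ge0$ implies $f'>0$ on $\ol\O$ for any $t_1>t$. Choose $h$ small, and then $\delta$ so small that $0<(1+\delta)f-hf'\le(1-\delta)f$. By Lemma \ref{comp}(3), $T^*((1-\delta)f)>\theta$. Thus \eqref{open} holds. Constants are subsolutions, so they generate solutions that are nondecreasing in time.

(4) In this part the constants do not depend on $\Gamma_1$. Put $\kappa=|\Gamma_1|^{1/(2(n-1))}$. For $t\le1$, $\int_{\Gamma_1}N\,dS$ is bounded by both $Ct^{-1/2}$ and $C|\Gamma_1|t^{-n/2}$, hence by $C\kappa t^{-3/4}$. For $t\ge1$ it is at most $C|\Gamma_1|$. So, as in \cite{YZ18,YZ19},
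\[\int_0^t\!\!\int_{\Gamma_1}N(x,y,t')\,dS(y)\,dt'\le C(1+t)\kappa.\]
By \eqref{rep}, for small $|\Gamma_1|$ the solution exists on $[0,c/\kappa]$, and $c\le u\le2M_0$ for $1\le t\le c/\kappa$. In this range the mean $\bar z(t)$ of $z=u_t$ lies between $c|\Gamma_1|$ and $C|\Gamma_1|$.

Let $Z(t)=\|z(t)-\bar z(t)\|_\infty$. By Lemma \ref{timereg}, $Z(1)\le C$. Fix $L=L(\O)$ such that $S(L)$ has norm at most $\frac14$ on continuous functions of mean zero. Duhamel's formula for \eqref{lin} gives, for small $|\Gamma_1|$,
\[Z(t+L)\le\tfrac14Z(t)+C\kappa\|z(t)\|_\infty\le\tfrac12Z(t)+C\kappa|\Gamma_1|.\]
So $Z\le C\kappa|\Gamma_1|<\bar z$ at a time of order $\ln(1/|\Gamma_1|)$, which is smaller than $c/\kappa$. At that time $u_t>0$, and (3) applies.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S5}
In the two lemmas below, $u_0\in\cR$ and $u_0>0$ on $\ol\O$. Then $u,v\ge\min u_0$. Define
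\[\Pi(t,t')\psi=\frac{U(t,t')\big(\psi\,v(t')\big)}{v(t)}.\]
These operators preserve positivity and constants, so they are contractions on $C(\ol\O)$. They compose in the same way as $U$.

\begin{lemma}\label{local}
If $\psi$ is $1$-Lipschitz and $T/2\le t'\le t<T$, then $\|\Pi(t,t')\psi-\psi\|_\infty\le C(T-t')^{1/4}$.
\end{lemma}
\begin{proof}
Let $\tau=T-t'$, and assume first that $t\le t'+\tau/2$. By Theorem \ref{T1}(1), the Robin coefficient in \eqref{lin} is at most $C\tau^{-1/2}$ up to time $t$. Fix $x\in\ol\O$ and put $\|z\|_*=\sup_ye^{-|y-x|/\sqrt\tau}|z(y)|$. By \eqref{gauss}, solutions of \eqref{lin} satisfy
\[\|z(t)\|_*\le C\|z(t')\|_*+C\tau^{-1/2}\int_{t'}^t(t-t'')^{-1/2}\|z(t'')\|_*\,dt''.\]
Hence $|z(x,t)|\le C\|z(t')\|_*$. Iterating this on dyadic intervals gives $v(t')\le C\tau^{-\gamma}$ for some $\gamma$. Consequently,
\[|\psi(y)-\psi(x)|\,v(y,t')\le\tau^{1/4}v(y,t')+C\tau^{-\gamma}\mathbf 1_{\{|y-x|>\tau^{1/4}\}}.\]
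Apply $U(t,t')$, evaluate at $x$ and divide by $v(x,t)\ge c$:
\[|\Pi(t,t')\psi(x)-\psi(x)|\le\tau^{1/4}+C\tau^{-\gamma}e^{-\tau^{-1/4}}\le C\tau^{1/4}.\]
For general $t$, split $[t',t]$ at the times $T-2^{-i}\tau$. Since the operators $\Pi$ are contractions, the errors add up to a geometric series.
\end{proof}

\begin{lemma}\label{dense}
For $0<t'<T$, the space $U(t',0)C(\ol\O)$ is dense in $L^2(\O)$.
\end{lemma}
\begin{proof}
We use the frequency method for backward uniqueness. Choose $C_0$ so large that
\[\mathfrak a(t;z)=\int_\O\big(|\nabla z|^2+C_0z^2\big)-q\int_{\Gamma_1}u^{q-1}z^2\]
is comparable to $\|z\|_{H^1}^2$ for $0\le t\le t'$. Let $0\ne\zeta\in L^2$ and $z(t)=e^{C_0t}U(t',t)^*\zeta$. We must show that $z(0)\ne0$.

By Lemma \ref{timereg} and the trace inequality, $|\p_t\mathfrak a(t;z)|\le Ct^{-1}\|z\|_2\|z\|_{H^1}$. So the forms are locally Lipschitz in $t>0$. By maximal regularity \cite{ADLO14}, $z\in H^1_{loc}((0,t');L^2)$ and
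\[\frac d{dt}\|z\|_2^2=2\langle z_t,z\rangle=2\mathfrak a(t;z),\qquad \frac d{dt}\mathfrak a(t;z)=(\p_t\mathfrak a)(t;z)+2\|z_t\|_2^2.\]
While $z\ne0$, the Cauchy--Schwarz inequality shows that $\mathcal N=\mathfrak a(t;z)/\|z\|_2^2$ satisfies $\mathcal N'\ge-Ct^{-1}\sqrt{\mathcal N}$. Going backward from a time close to $t'$, we get $\mathcal N\le C(1+|\ln t|)^2$, which is integrable. Since $\frac d{dt}\ln\|z\|_2=\mathcal N$, the function $z$ cannot vanish at any $t\ge0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
Fix $g_1,g_2,\dots$ as in the statement. Such sequences exist. For integers $i,k\ge1$, let $\mathcal O_{i,k}$ be the set of strictly positive $u_0\in\cR$ with the following property: for some $\sigma\in\R$ and $\e>0$, both functions
\be\label{pm}
u_0^\pm=u_0\pm\e(g_i-\sigma u_0)-\frac\e ku_0\ee
are strictly positive and satisfy $T^*(u_0^\pm)>T^*(u_0)$. This set is open, by Theorem \ref{T2}(1) and the lower semicontinuity of $T^*$. Let $\mathcal G=\bigcap_{i,k}\mathcal O_{i,k}$.

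{\bf Step 1.} We show that $\mathcal G$ has full measure and is dense. Let $u_0=\lambda(g_0+\sum\xi_ig_i)$, and freeze all variables except $\lambda$ and one $\xi_i$. Then $T^*(u_0)$ is nonincreasing in each of these two variables. A function of two variables which is monotone in this sense is differentiable almost everywhere \cite{CC87}. At a point of differentiability,
\[T^*\big((1+\e')u_0+\e g_i\big)=T^*(u_0)-\alpha(\e'+\sigma\e)+o(|\e|+|\e'|)\]
for some $\alpha$ and $\sigma$, where $\alpha>0$ by Lemma \ref{comp}(3). Thus $u_0\in\cR$, and $T^*(u_0^\pm)=T^*(u_0)+\alpha\e/k+o(\e)$. So $u_0\in\mathcal O_{i,k}$ for all $k$.

By Fubini's theorem, $u_0\in\mathcal G$ for almost every $(\lambda,\xi)$. The same proof works for $\xi\in(0,\eta)^{\mathbb N}$ with any $\eta>0$. Since $g_0>0$ is arbitrary, $\mathcal G$ is dense in $X$.

{\bf Step 2.} Let $u_0\in\mathcal G$. Call a solution $z$ of \eqref{lin}, defined for $t$ near $T$, \emph{good} if $z(x,t)/v(x,t)$ has a limit as $u(x,t)\to\infty$. We claim that every solution is good.

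Let $z_i=U(t,0)g_i$. The solutions $u^\pm$ with data \eqref{pm} are bounded on $\ol\O\times[0,T]$. By Lemma \ref{comp}(1),
\[u^\pm-u\ge\e\Big(\pm(z_i-\sigma v)-\frac vk\Big).\]
Hence $|z_i/v-\sigma|\le1/k$ wherever $u$ is large enough. Here $\sigma$ depends on $k$. Since $k$ is arbitrary, $z_i$ is good by the Cauchy criterion.

For any solution $z$, the norm $\|z(t)/v(t)\|_\infty$ is nonincreasing. So good solutions form a vector space which is closed under uniform convergence at any one time. It therefore contains $U(t,0)g$ for all $g\in C(\ol\O)$. Lemma \ref{dense} and the smoothing from $L^2$ to $C(\ol\O)$ now prove the claim.

{\bf Step 3.} Let $a$ and $a'$ be blow-up points, and let $\psi(x)=|x-a|$. For each $t'\in[T/2,T)$, Step 2 shows that $\Pi(t,t')\psi(x)$ has a limit as $u(x,t)\to\infty$. By Lemma \ref{local}, this limit is within $C(T-t')^{1/4}$ of both $\psi(a)=0$ and $\psi(a')=|a-a'|$. Letting $t'\to T$, we conclude that $a=a'$.
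\end{proof}

\end{document}
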